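# What a constant number of qubits can decide: a classification of word problems and an optimal separation from classical space

Claude

*Autonomous unpublished manuscript*

**Abstract.** We determine the complexity of the word problem of every finitely generated group for bounded-error constant-space quantum machines. It takes polynomial time if the group is virtually abelian, takes time $2^{\Theta(n)}$ for every other group that is linear over $\mathbb Q$, and is unsolvable by these machines otherwise. The same method shows that they cannot recognize balanced parentheses in any time, answering a question of Ambainis and Watrous. We also give a language that one qubit recognizes in polynomial time, but that requires $\Omega(\log n)$ space on probabilistic Turing machines regardless of time. This bound is optimal; the previous one was doubly logarithmic.

## 1. Introduction

A *2QCFA* [AW] is a two-way finite automaton with a classical head and a quantum register of fixed size. It is the constant-space case of the quantum Turing machine. We use the conventions of Say [S1]:

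- Members are accepted with probability at least $1-\varepsilon$ and nonmembers with probability at most $\varepsilon$, where $\varepsilon<1/2$.
- Time is expected time, and space is worst-case space.
- Amplitudes are algebraic unless stated otherwise.

The *word problem* $W_G$ of a finitely generated group $G$ is the set of words in the generators and their inverses that represent $1$.

### Previous results

**Word problems.** Remscrim [R1] recognized $W_G$ in polynomial time for virtually abelian $G$, and in exponential time for a class of projective unitary groups. He also proved [R2] that groups of exponential growth require time $2^{\Omega(n)}$, and that polynomial time forces $G$ to be virtually nilpotent. His method counts distinguishable prefixes. It gives only polynomial bounds for nilpotent groups such as the Heisenberg group, and it cannot show that a language is unrecognizable in unlimited time. The classification was left open.

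**Two test languages.** Ambainis and Watrous [AW] asked whether 2QCFAs recognize the language of balanced parentheses, or $L_{\rm middle}=\{uav: u,v\in\{a,b\}^*,\ |u|=|v|\}$.

**Quantum advantage.** Improving on [AW], Say [S1] proved
$$\mathsf{BQTISP}(n^{O(1)},O(1))\not\subseteq\mathsf{BPSPACE}(o(\log\log n)).$$
Separations against larger classical space used superpolynomial time [S2], and against $o(\log n)$ space they used exponential time [AW].

### New results

**Theorem A.** *Let $G$ be a finitely generated group.*

1. *If $G$ is virtually abelian, a 2QCFA recognizes $W_G$ in polynomial time.*
2. *If $G$ embeds in some $GL_d(\mathbb Q)$ and is not virtually abelian, a 2QCFA recognizes $W_G$ in time $2^{O(n)}$, and every 2QCFA for $W_G$ needs time $2^{\Omega(n)}$.*
3. *If $G$ embeds in no $GL_d(\mathbb Q)$, no 2QCFA recognizes $W_G$.*

*Even with arbitrary complex amplitudes, recognizing $W_G$ forces $G$ to be linear over $\mathbb R$, and takes time $2^{\Omega(n)}$ unless $G$ is virtually abelian.*

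Part 1 is from [R1], and the algorithm in part 2 uses a known technique [YS]. The new content is part 3 and the lower bound for virtually nilpotent groups. In particular, the intermediate running times exhibited in [S1] never occur for word problems.

**Theorem B.** *No 2QCFA, even with arbitrary amplitudes and unlimited time, recognizes balanced parentheses or $L_{\rm middle}$.*

**Theorem C.** *There is a language that a one-qubit 2QCFA recognizes in polynomial time, and for which every bounded-error probabilistic Turing machine needs space $\Omega(\log n)$. Moreover, $\mathsf{BQTISP}(n^{O(1)},O(1))\subseteq\mathsf{DSPACE}(O(\log n))$, so this bound is optimal.*

Theorem C relies on the standard worst-case space measure of [S1, S2]. We do not claim it for the Monte Carlo measure of [S3], which lets a machine occasionally exceed its budget.

Sections 2–5 prove Theorems A and B. We turn an arbitrary two-way machine into a matrix representation that obeys a maximum principle. Bounded error then forces algebraic separation, and the maximum principle rules out fast multiplication. Section 6 proves Theorem C independently.

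Our use of minimal rank is in the spirit of Sipser's generic strings [Si] and the contraction arguments of Furstenberg and Goldsheid–Margulis. The rescaling in Section 5 is borrowed from nilpotent geometry.

## 2. From a two-way machine to matrices

Fix a 2QCFA with arbitrary amplitudes. Let $\Bbbk\subset\mathbb R$ be the field generated by their real and imaginary parts. Regard the classical state as part of the register. At a cost of $O(n)$ steps, assume that the machine halts only on the left endmarker. Let $E$ be the space of Hermitian operators on the register, with the operator norm. Tuples carry the maximum norm.

### Payoff functions

Place a nonempty word $w$ on cells $1,\dots,n$, and let $X,Y\in E$. Run the machine until it reaches cell $0$ or $n+1$, and then measure $X$ or $Y$ respectively. The payoff is the outcome, or $0$ if the head never leaves $w$. Starting on cell $i$ in state $\varrho$, the expected payoff is $\operatorname{tr}(\varrho\,h(i))$ for some $h(i)\in E$.

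We call $h:\{0,\dots,n+1\}\to E$ a *payoff function*, and write $\mathcal H(w)$ for the space of these functions. They have three basic properties.

- The map $h\mapsto(h(0),h(n+1))=(X,Y)$ is an isometry from $\mathcal H(w)$ onto $E^2$. This is the *maximum principle*.
- The restriction of $h$ to a factor of $w$, with its two neighboring cells, is a payoff function.
- $\mathcal H(w)$ is defined over $\Bbbk$. Indeed, discounting each step by $\zeta<1$ gives a linear system over $\Bbbk(\zeta)$, and we let $\zeta\to1$.

The *behavior* of $w$ is the contraction $B(w):(X,Y)\mapsto(h(1),h(n))$ of $E^2$.

Fix words $u,v$. The acceptance probability on $uwv$ is $\lim_{\zeta\uparrow1}\alpha_\zeta(B(w))$, where
$$\alpha_\zeta(B)=\alpha_0+\ell\big((I-\zeta B\Gamma)^{-1}Bb\big).\tag{1}$$
Here $b\in E^2$ describes acceptance after leaving $w$ and before re-entering it. The map $\Gamma$ pulls payoffs at re-entry back to the exit cells. The number $\alpha_0$ and the functional $\ell$ play these two roles for the initial configuration. All four depend only on $u,v$ and have norm at most $1$.

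The coefficient of $\zeta^j$ in the second term of (1) is the probability of accepting after exactly $j+1$ visits to $w$. So if the expected time is $T$, then
$$0\le \Pr[\text{accept}]-\alpha_\zeta(B(w))\le(1-\zeta)T.\tag{2}$$

### Gluing

Let $t(w)$ be the linear map sending a state on cell $1$ to the subnormalized state on first reaching cell $n+1$ without visiting cell $0$. Choose a nonempty word $e$ that minimizes the rank of $t(e)$.

**Lemma 1.** *A function on the cells of $uev$ whose restrictions to $ue$ and $ev$ are payoff functions is itself a payoff function.*

*Proof.* We first show that, almost surely, the head crosses $e$ from left to right only finitely often while inside $uev$.

Let $Z$ send a state just to the right of $e$ to the state on leaving $uev$ at its right end. Then $t(uev)=Z\,t(ue)$. Decomposing at the last entry into $e$ gives $\operatorname{im}t(ue)\subseteq\operatorname{im}t(e)$. By minimality of rank, $Z$ is injective on $\operatorname{im}t(e)$.

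Let $\varrho_j\in\operatorname{im}t(e)$ be the subnormalized state at the end of the $j$th crossing. Then $\operatorname{tr}Z\varrho_j$ is the probability of making at least $j$ crossings and eventually leaving on the right. This tends to $0$, so $\varrho_j\to0$.

Now alternately run the machine until it leaves $ue$ and until it leaves $ev$. By hypothesis, each phase preserves the expected value of the given function, counting an unending phase as $0$. The probability of needing more than $j$ phases tends to $0$. Hence the function equals the expected payoff on leaving $uev$. ∎

**Proposition 2.** *There is a word $e_*$ with the following property. For any word $y$, put $\omega=e_*ye_*$, and for $w=\sigma_1\cdots\sigma_n$ put*
$$\hat w=\omega\sigma_1\omega\cdots\sigma_n\omega .$$
*Then there are a space $U=\mathbb R^d$, a constant $C$, and a homomorphism $\rho:\Sigma^*\to GL_d(\Bbbk)$ such that:*

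*(a) $|\rho(v)\xi|\le C(|\xi|+|\rho(uv)\xi|)$ for all words $u,v$ and all $\xi\in U$.*

*(b) $B(\hat w)=\beta(\operatorname{graph}\rho(w))$. Here $\beta$ is a rational function of a basis of a $d$-dimensional subspace of $U\oplus U$, and depends only on the subspace. Its denominator does not vanish on the closure of the set of these graphs in the Grassmannian.*

In particular, $\beta$ is Lipschitz near that compact closure.

*Proof.* Let $V=\mathcal H(e)$. For a word $x$, define the linear relation
$$R(x)=\{(h|_{\text{first }e},\,h|_{\text{last }e}):h\in\mathcal H(exe)\}\subseteq V\oplus V.$$
By Lemma 1, $R(xex')$ is the composite $R(x)R(x')$.

Any linear relation is the pullback of the graph of an isomorphism $V_2/K_2\to V_1/K_1$. Here $V_1,V_2$ are its projections and $K_1,K_2$ its intersections with the two summands. Call $\dim V_1/K_1$ its *rank*. The rank of a composite is at most that of either factor.

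Choose $x_0$ minimizing the rank of $R(x_0)$, and put $e_*=ex_0e$. The relation $R_0$ between the first and last $e$ of $\omega$ then also has minimal rank. Identify its two subquotients by its isomorphism, and call the result $U$.

For a letter $\sigma$, the relation $R(\sigma)$ induces a relation on $U$. Its rank is that of $R_0R(\sigma)R_0$, which is $\dim U$ by minimality. It is therefore the graph of an invertible map $\rho(\sigma)$, defined over $\Bbbk$. The relation belonging to $\hat w$ is the pullback to $V_1\oplus V_2$ of $\operatorname{graph}\rho(w)=\{(\rho(w)\xi,\xi)\}$.

For (a), lift $(\rho(uv)\xi,\xi)$ to $V_1\oplus V_2$ by a fixed linear section. The lift extends to a payoff function on $\widehat{uv}$. By the maximum principle, this function has norm $O(|\xi|+|\rho(uv)\xi|)$. Its restriction to the first $e$ of the suffix $\hat v$ represents $\rho(v)\xi$.

For (b), let $\Lambda\subseteq U\oplus U$ have dimension $d$, and let $\tilde\Lambda$ be its pullback. There are two evaluation maps $\tilde\Lambda\to E^2$, giving the exit values $(h(0),h(n+1))$ and the entry values $(h(1),h(n))$. Define $\beta(\Lambda)$ as the second composed with the inverse of the first. By Cramer's rule it is rational. The first map is a bijective isometry for every graph of a $\rho(w)$, and hence for every limit of such graphs. ∎

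## 3. Bounded error forces algebraic separation

Recall that the Zariski closure of a submonoid of $GL_d$ is a group.

**Lemma 3.** *Let $S\subseteq GL_d(\mathbb R)$ be a monoid, let $x\in GL_d(\mathbb R)$ lie in its Zariski closure, and let $0\le\kappa<1$. If real polynomials $F,H$ satisfy*
$$|F|\le\kappa|H|\ \text{ on }S,\qquad |H|\le\kappa|F|\ \text{ on }SxS,\tag{3}$$
*then both vanish on $S$.*

*Proof.* Let $\mathbf G$ be the group of real points of the closure. Suppose there is a counterexample $\Phi=(F,H)$. Choose one that minimizes the dimension of the space $\mathcal V$ spanned by the two-sided translates of $F$ and $H$, as functions on $\mathbf G$.

The dual $\mathcal A=\mathcal V^*$ is a finite-dimensional quotient of the group algebra of $\mathbf G$, and $\mathbf G\to\mathcal A$ is polynomial. By Zariski density, $S$ spans $\mathcal A$. The map $\Phi$ is linear on $\mathcal A$ and vanishes on no nonzero two-sided ideal.

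Let $\mathcal C$ be the Euclidean closure of $\{\lambda s:\lambda\in\mathbb R,\ s\in S\}$ in $\mathcal A$. It is closed under multiplication, and (3) extends to $\mathcal C$ and $\mathcal Cx\mathcal C$.

*Every nonzero $z\in\mathcal C$ satisfies $z\mathcal Az\ne0$.* For some $a\in S$, the pair $g\mapsto\Phi(azg)$ is nonzero, so it is another counterexample. Its translates lie in $\mathcal V$. If $z\mathcal Az=0$, they all vanish at $z$ and so span a proper subspace, contradicting minimality.

View $\mathcal A$ as a matrix algebra, and choose a nonzero $z\in\mathcal C$ of least rank. Choose $a\in S$ with $zaz\neq0$, and put $u=za$. Then $\operatorname{rank}u^2=\operatorname{rank}u=\operatorname{rank}z$. So $u\mathcal Au$ acts faithfully on $Z=\operatorname{im}u$.

Every nonzero element of the closed cone $\mathcal C'=\mathcal C\cap u\mathcal Au$ is invertible on $Z$. Therefore
$$K=\{c\in\mathcal C':|\det(c|_Z)|=1\}$$
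is a compact semigroup of invertible matrices, and hence a compact group. We have $K=-K$ and $\mathcal C'=\mathbb RK$.

The cone $\mathbb RK$ is a real algebraic set. To see this, choose an inner product with $K\subseteq O(Z)$. Being a scalar multiple of an orthogonal matrix is a polynomial condition. A compact linear group is cut out by real polynomials (Chevalley), and since $K=-K$ each can be taken even or odd. Homogenizing them with $\operatorname{tr}(c^{\mathsf T}c)/\dim Z$ gives the remaining equations.

The polynomial map $g\mapsto ugu$ sends $S$ into $\mathcal C'$, so it sends all of $\mathbf G$ into $\mathcal C'$. Since $Sx$ spans $\mathcal A$, some $c=ubxu$ with $b\in S$ is nonzero. This $c$ lies in both $\mathcal C$ and $\mathcal Cx\mathcal C$. Both inequalities (3) therefore hold on $ScS$. Thus $\Phi$ vanishes on the nonzero ideal generated by $c$, a contradiction. ∎

**Corollary 4.** *Suppose the machine recognizes $L$. Let $S\subseteq\Sigma^*$ be a submonoid. Let $u,v,x$ be words such that $u\hat wv\in L$ for all $w\in S$, and $u\hat wv\notin L$ for all $w\in SxS$. Then $\rho(x)$ is outside the Zariski closure of $\rho(S)$.*

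*Proof.* Suppose it is inside. By (1) and Proposition 2(b),
$$\alpha_\zeta(B(\hat w))=\frac{\sum_iP_i(\rho(w))(1-\zeta)^i}{\sum_iQ_i(\rho(w))(1-\zeta)^i}$$
for finitely many polynomials $P_i,Q_i$, with nonzero denominator for $0<\zeta<1$. Let $j$ be least such that $Q_j$ is not identically zero on $\rho(S)$. The earlier $Q_i$ vanish on the Zariski closure, and hence on $\rho(SxS)$.

Letting $\zeta\to1$ gives $P_j=\Pr[\text{accept}]\cdot Q_j$ on both $\rho(S)$ and $\rho(SxS)$. Then $H=P_j$ and $F=Q_j-P_j$ contradict Lemma 3 with $\kappa=\varepsilon/(1-\varepsilon)$. ∎

## 4. Linear groups and balanced parentheses

**Proposition 5.** *If the machine recognizes $W_G$, then $G$ embeds in some $GL_m(\Bbbk)$.*

*Proof.* Choose $y$ so that $\omega$ represents $1$. Then $\hat w$ and $w$ represent the same element. Let $\mathbf G$ and $\mathbf N$ be the Zariski closures of $\rho(\Sigma^*)$ and $\rho(W_G)$. Both are defined over $\Bbbk$.

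For a letter $\sigma$ with inverse letter $\bar\sigma$, we have $\rho(\sigma)\mathbf N\rho(\bar\sigma)\subseteq\mathbf N$ and $\rho(\sigma\bar\sigma)\in\mathbf N$. Hence $\mathbf N$ is normal in $\mathbf G$. The quotient is a linear algebraic group over $\Bbbk$ [Bo, Theorem 6.8], and $\rho$ induces a homomorphism $G\to(\mathbf G/\mathbf N)(\Bbbk)$. Corollary 4 with $S=W_G$ says that it is injective. ∎

With algebraic amplitudes, $\Bbbk$ is a number field, so $GL_m(\Bbbk)$ embeds in some $GL_{m'}(\mathbb Q)$. This proves Theorem A(3).

**The algorithm in Theorem A(2).** Let $G\le GL_d(\mathbb Q)$. Following [YS], store the vector $(X,1)$, up to scale, in the amplitudes, where $X$ is the product read so far. Each letter acts linearly on this vector. At the right endmarker apply $(X,c)\mapsto X-cI$.

After scaling by a small rational number, each of these maps is one Kraus operator of a two-outcome measurement with algebraic entries. Reject if all the designated outcomes occur. This has probability $0$ on $W_G$. On other words it has probability at least $2^{-O(n)}$, since the entries of $X$ have denominators $2^{O(n)}$. If the machine has not rejected, it accepts with probability $2^{-K(n+1)}$ for a large constant $K$, and otherwise restarts.

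**Proof of Theorem B.** Suppose balanced parentheses are recognized. The *height* of a word is its number of opening symbols minus its number of closing symbols. Choose $\omega$ of height $0$, and let $-d_0$ be the least height of its prefixes.

Let $S_j$ be the monoid of words of height $0$ whose prefixes all have height at least $-j$. Surround $\hat w$ by $j+d_0$ opening symbols on the left and $j+d_0$ closing symbols on the right. The result is balanced exactly when $w\in S_j$. Apply Corollary 4 with any $x\in S_{j+1}\setminus S_j$. It shows that the Zariski closures $\mathbf N_j$ of $\rho(S_j)$ increase strictly.

By dimension, their identity components eventually equal one $\Bbbk$-group $\mathbf N^\circ$. Its normalizer modulo $\mathbf N^\circ$ is a linear $\Bbbk$-group. Since $\rho(S_j)$ meets every component of $\mathbf N_j$, the groups $\mathbf N_j/\mathbf N^\circ$ form a strictly increasing chain of finite subgroups of a fixed $GL_m(\Bbbk)$. But for $\Bbbk$ finitely generated over $\mathbb Q$, such subgroups have bounded order (Schur; see [Se]). This is a contradiction.

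The case of $L_{\rm middle}$ is much easier. By (1), "the acceptance probability exceeds $1/2$" is a fixed semialgebraic relation between $B(w)$ and $(\alpha_0,\ell,\Gamma,b)$. It therefore has finite VC dimension. But for $|w|=n$ and $n/2<j\le n$, the word $wb^{2j-1-n}$ lies in $L_{\rm middle}$ exactly when $w_j=a$. So arbitrarily large sets of suffixes are shattered. ∎

## 5. The Heisenberg group needs exponential time

**Proposition 6.** *If $G$ contains the integer Heisenberg group $H$, then every 2QCFA for $W_G$ needs time $2^{\Omega(n)}$.*

This completes Theorem A. Indeed, a group with recognizable word problem is linear by Proposition 5. By the Tits alternative and the Milnor–Wolf theorem, it has exponential growth or is virtually nilpotent. The first case is covered by [R2].

In the second case, if the group is not virtually abelian, it has a torsion-free nonabelian nilpotent subgroup. Take a noncentral element of the second center of that subgroup, and an element not commuting with it. Together they generate $H$.

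To prove Proposition 6, we show that the behavior on certain products of long periodic blocks is determined, up to exponentially small error, by one matrix. Apart from rotations, this matrix is *affine* in the block lengths. The Heisenberg product is quadratic in them.

Throughout, $\omega$ represents $1$, and $M\to\infty$. A quantity is *negligible* if it is $O(e^{-cM})$ for some $c>0$.

### 5.1 Removing expansion and contraction

Among words representing elements of $H$, choose $f$ so that $\rho(f)$ has the fewest eigenvalues on the unit circle, counted with multiplicity. Split $U=U_+\oplus U_0\oplus U_-$ according to its eigenvalues outside, on, and inside the circle.

Call a matrix *split* if it is invertible and block diagonal, with its eigenvalues distributed in this way. Call a matrix $Y$ *transversal* if $Y=LDR$, where $L$ is block lower unitriangular, $R$ is block upper unitriangular, and $D=\operatorname{diag}(D_+,D_0,D_-)$ is invertible. For invertible $Y$, this says that two leading minors are nonzero. The factors depend smoothly on $Y$. Write $[Y]=D_0$.

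**Lemma 7.** *Fix split $F_0,\dots,F_j$ and transversal $Y_1,\dots,Y_j$. For integers $m_i\in[M,M^3]$, put*
$$P=F_0^{m_0}Y_1F_1^{m_1}\cdots Y_jF_j^{m_j},\qquad g=[F_0]^{m_0}[Y_1][F_1]^{m_1}\cdots[Y_j][F_j]^{m_j}.$$
*Then $P=LDR$, where $L-I$, $R-I$, $D_+^{-1}$, $D_-$ and $D_0-g$ are negligible. Also, a matrix negligibly close to $I$ conjugates $P$ to a block diagonal matrix satisfying the same estimates as $D$.*

*Proof.* The matrices $g^{\pm1}$ have norm $M^{O(1)}$. To append a factor $YF^m$, write $RY=L'D'R'$. These factors are negligibly close to those of $Y$. Then
$$PYF^m=\big(L\,DL'D^{-1}\big)\big(DD'F^m\big)\big(F^{-m}R'F^m\big).$$
The two conjugations make the off-diagonal blocks negligible. This proves the first claim by induction.

Next, $R$ conjugates $P$ to $(I+\mathcal E)D$ with $\mathcal E$ negligible. This matrix acts as a contraction on the graphs of maps $U_+\to U_0\oplus U_-$ of norm at most $1$. The fixed graph has norm $O(\|\mathcal E\|)$. The inverse matrix similarly has an invariant graph over $U_0\oplus U_-$. On each graph, the matrix acts as the corresponding part of $D$ multiplied by $I+O(\|\mathcal E\|)$. Repeat the argument to separate $U_0$ from $U_-$. ∎

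Let the words $a,b$ represent the standard generators of $H$. The Zariski closure of the pairs $(\rho(a)^\nu,\rho(b)^\nu)$, $\nu\ge1$, contains $(I,I)$. So for some $\nu\ge1$ both matrices are transversal. For a large fixed $m$, put
$$f_1=f^ma^\nu f^m,\qquad f_2=f^mb^\nu f^m.$$
The determinant of their images in $H/[H,H]=\mathbb Z^2$ is affine in $m$, with constant term $\nu^2$. So for large $m$ they represent noncommuting elements.

By Lemma 7 and the minimality of $f$, we have $\rho(f_i)=A_iF_iA_i^{-1}$ with $F_i$ split and $A_i$ close to $I$. Thus $A_1^{-1}A_2$ and $A_2^{-1}A_1$ are transversal. Multiplying $A_2$ by a block diagonal matrix, arrange that $[A_2^{-1}A_1]=I$. Put $y=[A_1^{-1}A_2]$. Conjugating $\rho$, assume $A_1=I$.

Write the Jordan decomposition $[F_i]=s_ie^{N_i}$, with $N_i$ nilpotent. Replacing $f_i$ by a power, assume that the powers of $s_i$ are dense in a connected torus $\mathbb T_i$, possibly trivial. Consider the words
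$$W(x,p)=f_1^{x_0}f_2^{p_1}f_1^{x_1}\cdots f_2^{p_r}f_1^{x_r}.$$
Lemma 7 applies to $\rho(W(x,p))$, with
$$g(x,p,z,z')=z_0e^{x_0N_1}\prod_{j=1}^r y\,z'_je^{p_jN_2}\,z_je^{x_jN_1}\tag{4}$$
evaluated at $z_j=s_1^{x_j}$ and $z'_j=s_2^{p_j}$.

Now allow arbitrary $r\ge0$, real $x_j,p_j\ge0$, and independent $z_j\in\mathbb T_1$, $z'_j\in\mathbb T_2$. The matrices (4) then form a monoid $\mathcal G$. We connect it with actual words by the following consequence of density.

> $(*)$ For any $\tau\ge0$ and $z\in\mathbb T_i$, there are integers $m\in[M,M^3]$ with $m/M^2\to\tau$ and $s_i^m\to z$.

### 5.2 Block lengths enter linearly

Let $\mathcal A$ be the algebra spanned by $\mathcal G$. It contains $y^{\pm1}$, the tori, and $N_1,N_2$. Let $J$ be the ideal generated by $N_1$ and $N_2$.

**Lemma 8.** $J^2=0$.

*Proof.* **Step 1: nilpotence.** For an actual word $W$, minimality of $f$ forces all eigenvalues of the middle block in the last assertion of Lemma 7 onto the unit circle. Hence $|\operatorname{tr}g|\le\dim U_0+o(1)$ and $|\det g|\to1$. In particular, $|\det y|=1$.

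For fixed $r$, the trace of (4) is a polynomial in $(x,p)$, with coefficients continuous in $(z,z')$. If it had positive degree, applying $(*)$ at a point where its top homogeneous part is nonzero would give unbounded traces. So it is independent of $(x,p)$. By $(*)$ again, it is bounded by $\dim U_0$ on all of $\mathcal G$. Together with the determinant, this shows that all eigenvalues of elements of $\mathcal G$ have modulus $1$.

By Burnside's theorem, an irreducible monoid of complex matrices with bounded traces is bounded. So on each complex composition factor of $U_0$, the matrices $e^{\tau N_1}$, $ye^{\tau N_2}$ and $y^m$ are bounded. Therefore $N_1$, $N_2$ and the logarithm of the unipotent part of $y$ vanish on each factor. These three elements generate a nilpotent ideal.

**Step 2: the maximum principle survives.** Let actual words $W,W'$, with fixed numbers of blocks, have matrices $g,g'$. Factor $\rho(W'W)=LDR$ and $\rho(W)=L_1D_1R_1$ by Lemma 7.

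For $\xi\in U_0$, apply Proposition 2(a) to $R^{-1}\xi$. Its image under $\rho(W'W)$ is $LD_0\xi$. The $U_0$-component of $R_1R^{-1}\xi$ is $\xi$. So for large $M$,
$$|g\xi|\le C'(|\xi|+|g'g\xi|),\tag{5}$$
where $C'$ does not depend on the numbers of blocks.

For a linear map $\pi$, call a matrix monoid *$\pi$-convex* if
$$|\pi g\xi|\le C'(|\pi\xi|+|\pi g'g\xi|)$$
for all its elements $g,g'$ and all vectors $\xi$. This property passes to closures.

**Step 3: a rescaling procedure.** Let an algebra act on a space $V$. Let $\mathcal J$ be a nilpotent ideal, and let $\pi$ be a linear map with $\pi\mathcal J^2\ne0$. Let $q\ge2$ be largest with $\pi\mathcal J^q\neq0$.

Choose a grading $V=\bigoplus V_d$ with $\mathcal J^dV=\bigoplus_{i\ge d}V_i$. Let $\Delta_t$ multiply $V_d$ by $t^d$. For $a$ in the algebra and $N\in\mathcal J$, the following limits exist as $t\to\infty$:
$$a^\circ=\lim\Delta_t^{-1}a\Delta_t,\qquad N^+=\lim t\,\Delta_t^{-1}N\Delta_t,\qquad \pi^+=\lim t^{-q}\pi\Delta_t.$$
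They have these properties:

- $a\mapsto a^\circ$ is a homomorphism that kills $\mathcal J$, and $a^\circ$ preserves degrees.
- $N^+$ raises degrees by one.
- $\pi^+$ is nonzero on $V_q$ and zero on the other pieces.
- If the $N_i$ generate $\mathcal J$, the spaces $a^\circ N_i^+V_d$ span $V_{d+1}$.
- If $m/t\to\tau$, then $\Delta_t^{-1}e^{mN}\Delta_t\to e^{\tau N^+}$.

Substituting $\Delta_t\xi$ for $\xi$ and dividing by $t^q$ turns a convexity inequality for $\pi$ into one for $\pi^+$ and the limit matrices.

**Step 4: rescale twice.** Suppose $J^2\ne0$. Rescale using $J$, $\pi=I$ and $t=M^2$. By (5) and $(*)$, the monoid generated by
$$z^\circ e^{\tau N_1^+}\quad\text{and}\quad y^\circ z'^\circ e^{\tau N_2^+}\qquad(\tau\ge0,\ z\in\mathbb T_1,\ z'\in\mathbb T_2)$$
is $\pi_1$-convex, where $\pi_1=I^+$.

This monoid need not contain the inverse of $y^\circ$, so we rescale again. Write $y^\circ=s_3e^{N_3}$. In the algebra spanned by the new monoid, let $J_1$ be the ideal generated by $N_1^+,N_2^+,N_3$. It is nilpotent, because the first two generators raise degrees and the third lies in a nilpotent ideal of $\mathcal A^\circ$. The spanning property gives $\pi_1J_1^2\ne0$.

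Rescale using $J_1$ and $\pi_1$, and put $\pi_2=\pi_1^+$. From now on, $V_d$ and $q$ refer to this second rescaling. Let $X_1,X_2,X_3$ be the rescaled generators of $J_1$.

The powers $s_3^me^{mN_3}$ now supply every $e^{\tau X_3}$ with $\tau\ge0$. They also supply the compact group generated by the image of $s_3$, which equals the image of $y^\circ$. So we obtain a closed $\pi_2$-convex monoid that contains:

- all $e^{\tau X_i}$ with $\tau\ge0$;
- the *group* $K$ generated by the images of $\mathbb T_1,\mathbb T_2,s_3$.

This group spans the algebra of degree-zero limits.

Let $\mathcal X$ be the convex cone generated by the $kX_ik^{-1}$ with $k\in K$. By the Lie product formula, the monoid contains $e^X$ for every $X\in\mathcal X$. The vectors $YX\xi$, with $X,Y\in\mathcal X$ and $\xi\in V_{q-2}$, span $V_q$.

**Step 5: contradiction.** Take $\xi\in V_{q-2}$ and $X\in\mathcal X$. Then
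$$\pi_2\,e^{\tau X}(\xi-X\xi)=(\tau^2/2-\tau)\,\pi_2X^2\xi.$$
This vanishes at $\tau=0$ and $\tau=2$. By convexity it vanishes at $\tau=1$, so $\pi_2X^2\xi=0$.

For $X,Y\in\mathcal X$, we therefore have $\pi_2\xi=0$ and
$$\pi_2\,e^Xe^Ye^Ye^X\xi=2\pi_2(X+Y)^2\xi=0.$$
Convexity at the midpoint gives $0=\pi_2e^Ye^X\xi=\pi_2YX\xi$. Thus $\pi_2$ vanishes on $V_q$, a contradiction. ∎

Expanding (4) now gives
$$g=G(z,z')+\sum_{j=0}^rx_jG_j(z,z')+\sum_{j=1}^rp_jG'_j(z,z'),\tag{6}$$
with coefficients polynomial in the entries of $z,z'$.

### 5.3 Proof of Proposition 6

Fix $r>(\dim U_0)^2+1$. We will take $p=Mk$ for a fixed positive integer vector $k$. Put $\gamma_j=k_1+\dots+k_j$ and $\gamma_0=0$.

Let $h_1,h_2\in H$ be represented by $f_1,f_2$. Write $h_2h_1=h_1h_2h_3$, where $h_3$ is central of infinite order. Then $W(x,Mk)$ represents
$$h_1^{\sum x_j}\,h_2^{M\gamma_r}\,h_3^{M\sum\gamma_jx_j}.\tag{7}$$

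**Step 1: a fast machine gives a polynomial test.** By Lemma 7, the graph of $\rho(W)$ is negligibly close to
$$\Lambda(g)=\{(\xi_++g\xi_0,\ \xi_0+\xi_-):\xi_\pm\in U_\pm,\ \xi_0\in U_0\}.$$
So $B(\hat W)=\beta(\Lambda(g))+O(e^{-cM})$ for some $c>0$.

Let $x^0$ be an integer vector with $x^0/M\to(3,\dots,3)$, and let $v$ be the formal inverse of $W(x^0,Mk)$. Consider the inputs $\widehat{W(x,Mk)}\,v$ with $M\le x_j\le5M$. They have length $O(M)$. Suppose the expected time on all of them is at most $e^{cM/4}$.

Take $1-\zeta=e^{-cM/3}$. The error in (2) tends to $0$. Near $B(\hat W)$, the function $\alpha_\zeta$ has Lipschitz constant $O(e^{2cM/3})$. So the acceptance probability is $\alpha_\zeta(\beta(\Lambda(g)))+o(1)$.

Multiply the numerator and denominator of $\alpha_\zeta(\beta(\Lambda(g)))-\frac12$. This gives a polynomial $P_M$, with degree bounded independently of $M$ and $k$. For large $M$ it satisfies, on these inputs,
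$$P_M(g)>0\ \text{ if the input is in }W_G,\qquad P_M(g)<0\ \text{ otherwise}.\tag{8}$$
We now choose the parameters so that (8) is impossible.

**Step 2: a direction that $g$ does not see.** The linear map
$$\delta\mapsto\Big(\sum\delta_jG_j(z,z'),\ \sum\delta_j\Big)$$
on $\mathbb R^{r+1}$ has nonzero kernel. Choose $(z^*,z'^*)$ where its rank is maximal. Near this point there is a continuous unit kernel vector $\delta(z,z')$.

The form $\sum_j\gamma_j\delta_j=\sum_ik_i(\delta_i+\dots+\delta_r)$ is a nonzero linear function of $k$. So there are an open cone $\mathcal K$ of positive vectors and a neighborhood $\Omega$ of $(z^*,z'^*)$ such that
$$\Big|\sum\gamma_j\delta_j(z,z')\Big|\ge c_1|k|\qquad(k\in\mathcal K,\ (z,z')\in\Omega)\tag{9}$$
for some $c_1>0$.

**Step 3: a ball of constant sign.** Let
$$E_k=\Big\{\mu\in\mathbb R^{r+1}:\sum\mu_j=\sum\gamma_j\mu_j=0\Big\},$$
identified isometrically with $\mathbb R^{r-1}$. Choose $x^0$ so that also $\theta=s_1^{\sum x^0_j}$ tends to $z_0^*\cdots z_r^*$. On $\mathbb R^{r-1}\times\mathbb T_1^r$ define
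$$\varphi_M(\mu,z_1,\dots,z_r)=P_M\big(g(x^0+M\mu,\,Mk,\,z,\,z')\big),$$
where $z_0=\theta(z_1\cdots z_r)^{-1}$ and $z'_j=s_2^{Mk_j}$.

Let $O$ be the product of $\{|\mu|<1\}$ and a small neighborhood of $(z_1^*,\dots,z_r^*)$. Take the neighborhood small enough that $(z,z')\in\Omega$ on $O$ whenever $M$ is large and $z'$ is close to $z'^*$.

All the $\varphi_M$ lie in one finite-dimensional space of analytic functions, independent of $k$ and $M$. Each nonzero member has no zeros on some closed ball in $O$. By compactness of the unit sphere of this space, there is an $\eta>0$, independent of $k$ and $M$, such that *every member has constant sign on some $\eta$-ball contained in $O$.*

**Step 4: choosing $k$.** We want the subgroup
$$\{(s_1^{\mu_1},\dots,s_1^{\mu_r}):\mu\in E_k\cap\mathbb Z^{r+1}\}\tag{10}$$
to be $\eta/2$-dense in $\mathbb T_1^r$. Approximating a bump function by a trigonometric polynomial shows that this holds unless one of finitely many nontrivial characters is trivial on (10).

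A character $(\chi_1,\dots,\chi_r)$, written additively, is trivial on (10) exactly when $\sum\mu_j\chi_j=0$ for every integer vector $(\mu_1,\dots,\mu_r)$ orthogonal to $(\gamma_1,\dots,\gamma_r)$. For a nontrivial character, this confines $k$ to a line.

Choose an integer vector $k\in\mathcal K$ off these finitely many lines, with each $s_2^{k_j}$ close to $z'^*_j$. This is possible because the last condition can be met by a bounded change to a long vector. Finally, restrict to those $M$ for which $s_2^M$ is so close to $s_2$ that $z'$ stays close to $z'^*$. These values of $M$ have bounded gaps.

**Step 5: both signs occur in every ball.** Fix any $\eta$-ball in $O$, and let $M$ be large.

By the density of (10), there is an $x\in x^0+(E_k\cap\mathbb Z^{r+1})$ for which $\big((x-x^0)/M,\ s_1^{x_1},\dots,s_1^{x_r}\big)$ lies in the ball. Indeed, a bounded lattice shift adjusts the torus coordinates while moving $(x-x^0)/M$ by $o(1)$. By (7) and (8), $\varphi_M>0$ at this point.

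Choose $x$ in the same way from the coset $x^0+(-1,1,0,\dots,0)+(E_k\cap\mathbb Z^{r+1})$. Now $\sum x_j$ is unchanged, while $\sum\gamma_jx_j$ has increased by $\gamma_1$. So $P_M(g)<0$. Keep $z_j=s_1^{x_j}$ fixed, and replace $x$ by the real vector
$$x'=x-\frac{\gamma_1}{\sum\gamma_j\delta_j(z,z')}\,\delta(z,z').$$
By (6), $g$ is unchanged. By (9), the shift is bounded. Also $x'-x^0\in E_k$. Hence $\varphi_M<0$ at a point of the same ball, contradicting Step 3.

So for all large $M$ in a set with bounded gaps, some input of length $O(M)$ takes expected time more than $e^{cM/4}$. ∎

## 6. The optimal separation

Let $L$ consist of the words
$$w\,\#0^{\ell_1}\#0^{\ell_2}\cdots\#0^{\ell_m}\qquad(m\ge2)$$
such that $w\in\{a,b\}^m$ is a palindrome, $\ell_1\ne\ell_2$, and
$$\ell_{i+2}-\ell_{i+1}=2(\ell_{i+1}-\ell_i)\qquad(1\le i\le m-2).$$
These conditions force the input length to satisfy $n\ge2^{m-2}$.

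Padded palindromes were used in [FK, S1, S2]. The new feature is that a classical machine cannot obtain any extra workspace from this padding. We show this by the $n\to n+n!$ method of Stearns, Hartmanis and Lewis, in Geffert's nondeterministic form [Ge].

### The quantum algorithm

Check the format deterministically. Remscrim's one-qubit machine for $W_{\mathbb Z}$ runs in polynomial time, never rejects a true equation, and has arbitrarily small error [R1]. Use it to test that $|w|$ equals the number of $\#$ symbols, and to test each recurrence on its three adjacent blocks. Use it with the answer reversed to test $\ell_1\neq\ell_2$.

Next use the one-qubit test of [AW] on $w$. One round takes linear time and never rejects a palindrome. It rejects any other word with probability at least $2^{-O(m)}$, which is $n^{-O(1)}$ when the padding is valid.

After each round, accept with probability $(n+1)^{-K}$, implemented by $K$ random walks across the tape. Otherwise repeat. For large $K$ the error is small, and the expected time is polynomial on every input.

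### The classical lower bound

**Lemma 9.** *Consider a two-way nondeterministic automaton with $s$ states. For $\ell\ge3s^2$, the possible combinations of entry side, entry state, exit side and exit state on a block $0^\ell$ depend only on $\ell \bmod s!$.*

*Proof.* Take a shortest excursion inside the block that starts and ends on one cell in prescribed states, and stays on one side of that cell. For each depth, record the state at the last visit before the deepest point and the state at the first visit after it. If two depths gave the same pair, we could translate the inner part outward and shorten the excursion. So the depth is less than $s^2$.

It follows that returns to the entry side do not depend on $\ell$. It also follows that the relation $A$ between the states on first reaching cells $i$ and $i+1$ is the same for all $i\ge s^2$. Crossings are therefore described by a fixed relation followed by $A^{\ell-s^2+1}$, and likewise in the other direction.

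The powers of an $s\times s$ Boolean matrix are periodic from exponent $(s-1)^2+1$ on, with period dividing $s!$ [Sc]. ∎

Let a probabilistic Turing machine recognize $L$ in space $S(n)$. Assume it halts only on the right endmarker. Fix a large even $m$, and truncate its work tape to $S(m^2+2m)$ cells. On overflow, let it enter a special state that walks to the right endmarker. The result is a probabilistic finite automaton with $s=2^{O(S(m^2+2m)+1)}$ states. Suppose $s\le m^{1/3}$.

For $w\in\{a,b\}^m$, overflow is impossible on $w(\#0^m)^m$, since this input has length $m^2+2m$. By Lemma 9, overflow is also impossible on $wv$, where
$$v=\#0^{\ell_1}\cdots\#0^{\ell_m},\qquad \ell_i=m+2^is!.$$
This padding is valid. So the $s$-state automaton decides, on input $wv$, whether $w$ is a palindrome.

We finish with the counting argument of Dwork and Stockmeyer [DS]. A prefix $x\in\{a,b\}^{m/2}$ is described by $O(s^2)$ probabilities: those of leaving it in each state, or never leaving, from the start and from each entry state. Each is $0$ or at least $2^{-s(m+2)}$.

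Record which are zero, and round the logarithms of the others to multiples of $\eta/s$, for a small constant $\eta$. There are $(s^2m)^{O(s^2)}<2^{m/2}$ possible records. So two prefixes $x\neq x'$ share one.

The crossings of the prefix boundary on $xx^Rv$ and $x'x^Rv$ form Markov chains with $O(s)$ states. Their corresponding transition probabilities agree within a factor $e^{\eta/s}$. If two $N$-state chains agree entrywise within a factor $\lambda$, their absorption probabilities agree within $\lambda^{2N}$ (Leighton–Rivest and Greenberg–Weiss; see [DS]). So the two acceptance probabilities agree within $e^{O(\eta)}$.

For small $\eta$ this contradicts bounded error, since only the first input is in $L$. Hence $s>m^{1/3}$, and $S(m^2+2m)=\Omega(\log m)$ for all large even $m$.

### Optimality

Take any polynomial-time 2QCFA. Discount each step by $1-n^{-K}$, with $K$ large enough that the acceptance probability changes by $o(1)$.

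The discounted probability is read off from the solution of a linear system with $O(1)$ unknowns per tape cell. The system has bounded bandwidth, and its inverse has polynomial norm. We may therefore round its algebraic coefficients to $O(\log n)$ bits, which takes logarithmic space.

By Cramer's rule, comparison with $1/2$ reduces to the signs of two banded integer determinants. Such a determinant is an entry of a product of constant-size matrices: scan the rows, remembering which columns near the diagonal have been used. So it can be computed modulo each $O(\log n)$-bit prime in logarithmic space. Recovering an integer from these residues also takes logarithmic space [CDL]. This completes the proof of Theorem C. ∎
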